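\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Cc}{\mathcal{C}^\infty_0}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
\DeclareMathOperator{\capa}{cap}

\title{The negative spectrum of Schrödinger operators\\ on arbitrary Riemannian manifolds}
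\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a two-sided estimate of Fefferman--Phong type for the number and the Riesz means of the negative eigenvalues of $\Delta-V$, in terms of the ground states of disjoint open sets. It holds on every weighted manifold, the potential may change sign, and the constants depend neither on the geometry nor on the dimension. As consequences, Maz'ya's capacity criterion extends to all eigenvalues, and an integral bound of polynomial growth for the lowest eigenvalue implies the corresponding Cwikel--Lieb--Rozenblum or Lieb--Thirring inequality, with no loss in the exponent. We also show that the Fefferman--Phong trace inequality holds on every manifold when means over balls are replaced by heat averages.
\end{abstract}

\section{Introduction}

Fefferman and Phong \cite{Fe} showed that the negative spectrum of $\Delta-V$ on $\R^n$, where $n\geq3$, $\Delta=-\sum\partial_i^2$ and $V\geq0$, can be read from cubes. The first half of their theorem is the trace inequality, for $p>1$:
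\begin{equation}\label{eq:FP}
\int V\psi^2\leq C_{n,p}N_p(V)\int|\nabla\psi|^2,\qquad N_p(V)=\sup_{x,r}\,r^2\Big(\fint_{B(x,r)}V^p\Big)^{1/p}.
\end{equation}
The second half counts eigenvalues. Well separated cubes on which $V$ is large enough to bind a particle produce as many negative eigenvalues. Conversely, $Ck$ negative eigenvalues produce $k$ disjoint cubes on which $V$ is large. Both halves were later sharpened, see \cite{CWW,KS}.

Lansade \cite{La} asked how far this theory extends to manifolds, and which geometric assumptions it needs. He proved \eqref{eq:FP}, and a two-sided estimate of the lowest eigenvalue, under a relative Faber--Krahn inequality. Carron and Lansade \cite{CL} gave further criteria for the trace inequality. In $\R^n$, two-sided estimates for higher eigenvalues have also been obtained from the landscape function \cite{DFM,BFS}.

On a general manifold, the lowest eigenvalue is described by Maz'ya's capacity criterion \cite{Ma}. For the others, the two directions have been treated by different methods. Lower bounds on their number come from disjointly supported test functions, as in the work of Grigor'yan, Netrusov and Yau \cite{GNY}. Upper bounds come from a Sobolev inequality or a heat kernel bound \cite{LY,LS,FLS}, and may be far from the truth for a given potential.

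The closest general link between the two that we know is the higher order Cheeger inequality of Lee, Oveis Gharan and Trevisan \cite{LGT} and of Louis, Raghavendra, Tetali and Vempala \cite{LRTV}. See \cite{Mi} for manifolds and \cite{HMW} for capacities. In the present language it concerns $V\geq0$, and turns $2k$ negative eigenvalues into $k$ disjoint test functions after $V$ has been multiplied by a power of $\log k$. Such a factor is unavoidable for an individual $k$, and it prevents one from obtaining eigenvalue bounds of the right order.

The aim of this article is to show that the Fefferman--Phong principle nevertheless holds on every manifold, with no logarithmic loss. Cubes have to be replaced by open sets, and all multiples of the potential have to be tested, the large ones with a very small weight.

\subsection{Definitions and notations}

Throughout, $(M,g,\mu)$ is a connected Riemannian manifold without boundary, with a measure of smooth positive density. It need not be complete, so that domains with Dirichlet conditions are included. We write $\Delta$ for the nonnegative Friedrichs operator of the form $\int|\nabla\psi|^2\dd\mu$ on $\Cc(M)$, and $p_t(x,y)$ for its heat kernel. The conjugate exponent of $p$ is $p'$.

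A \emph{potential} is a real function $V\in L^1_{loc}(M)$ which is locally bounded from below. We set
\[
Q_V(\psi)=\int_M\big(|\nabla\psi|^2-V\psi^2\big)\dd\mu,\qquad
\lambda_j(V)=\inf_{\substack{E\subset\Cc(M)\\ \dim E=j}}\ \sup_{\psi\in E\setminus\{0\}}\frac{Q_V(\psi)}{\|\psi\|_2^2}.
\]
If the negative spectrum of $\Delta-V$ is discrete, it consists of the negative $\lambda_j(V)$. For $U$ open, $\lambda_1(V,U)$ is defined in the same way from $\Cc(U)$.

\begin{definition}
An open set $U$ is \emph{unstable} for $V$ if $\lambda_1(V,U)<0$. For $\gamma\geq0$ we let
\[
\cS_\gamma(V)=\sum_{j:\,\lambda_j(V)<0}|\lambda_j(V)|^\gamma,\qquad
\cP_\gamma(V)=\sup\sum_i|\lambda_1(V,U_i)|^\gamma,
\]
the supremum being over finite families of pairwise disjoint unstable sets.
\end{definition}

Thus $\cS_0$ counts negative eigenvalues and $\cP_0$ counts disjoint unstable sets. Infinite values are allowed. Since $Q_V(\psi)<0$ forces $\int V\psi^2\dd\mu>0$, both $\cS_\gamma(sV)$ and $\cP_\gamma(sV)$ are nondecreasing in $s>0$.

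For $F\subset U$ compact, $\capa(F,U)$ is the infimum of $\int|\nabla\psi|^2\dd\mu$ over the $\psi\in\Cc(U)$ with $\psi\geq1$ on $F$. We write $\capa(F)=\capa(F,M)$.

\subsection{Statements of the results}

\begin{theorem}\label{th:main}
Let $\gamma\geq0$ and $0<\beta<1$. There is a constant $C$, depending only on $\gamma$ and $\beta$, such that for every weighted manifold and every potential $V$:
\begin{equation}\label{eq:main}
\cP_\gamma(V)\leq\cS_\gamma(V)\leq C\sup_{s\geq1}\,e^{-s^\beta}\,\cP_\gamma(sV).
\end{equation}
\end{theorem}

The supremum cannot be restricted to a bounded range of $s$, and the statement is false for $\beta>1$ (see \ref{ss:gauss}). We leave the case $\beta=1$ open. Since the weight decays faster than any power, the two quantities have the same order of growth in the coupling constant:

\begin{corollary}\label{cor:growth}
For $\gamma\geq0$ and $q>0$ there is $C=C(\gamma,q)$ such that, for every $M$, every potential $V$ and every $\alpha_0\geq0$:
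\[
\sup_{\alpha>\alpha_0}\frac{\cP_\gamma(\alpha V)}{\alpha^q}\leq
\sup_{\alpha>\alpha_0}\frac{\cS_\gamma(\alpha V)}{\alpha^q}\leq
C\sup_{\alpha>\alpha_0}\frac{\cP_\gamma(\alpha V)}{\alpha^q}.
\]
The same holds when the suprema are replaced by $\limsup_{\alpha\to\infty}$, or by integrals over $(\alpha_0,\infty)$ with respect to $\mathrm d\alpha/\alpha$.
\end{corollary}

For $V\geq0$ this extends Maz'ya's criterion from the lowest eigenvalue to all of them. In particular it gives a necessary and sufficient condition for the bound $\cS_0(\alpha V)\leq C\alpha^q$.

\begin{theorem}\label{th:cap}
Let $V\geq0$ be a potential on a weighted manifold.
\begin{enumerate}
\item Let $\mathcal K(V)$ be the largest number of pairwise disjoint open sets $U_i$ containing compact sets $F_i$ with $\int_{F_i}V\dd\mu>\capa(F_i,U_i)$. Then, with an absolute constant $C$:
\[
\mathcal K(V)\leq\cS_0(V)\leq C\sup_{s\geq1}e^{-\sqrt s}\,\mathcal K(4sV).
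\]
\item For $q>1$, let $\mathcal M_q(V)$ be the supremum of $\ell c^q$ over all $c>0$ and all families of pairwise disjoint compact sets $F_1,\dots,F_\ell$ with $\int_{F_i}V\dd\mu>c\capa(F_i)$. Then, with $C_q$ depending only on $q$:
\[
(q')^{-q}\mathcal M_q(V)\leq\sup_{\alpha>0}\alpha^{-q}\cS_0(\alpha V)\leq C_q\,\mathcal M_q(V).
\]
\end{enumerate}
\end{theorem}

One may prefer a test by explicit averages, as in \eqref{eq:FP}. Balls will not do: on a noncompact doubling manifold, the local inequalities of \cite{La} imply the relative Faber--Krahn inequality (Proposition \ref{pr:converse}). Heat averages, on the other hand, require no hypothesis.

\begin{theorem}\label{th:heat}
Let $V\geq0$ be a potential on a weighted manifold, let $p>1$, $\kappa\geq0$, and set
\[
A(x,t)=t\Big(e^{-\kappa t}\int_Mp_t(x,y)V(y)^p\dd\mu(y)\Big)^{1/p}.
\]
Then for all $\psi\in\Cc(M)$:
\begin{equation}\label{eq:heat1}
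\int_MV\psi^2\dd\mu\leq4p'\,\big(\sup A\big)\int_M\big(|\nabla\psi|^2+\kappa\psi^2\big)\dd\mu.
\end{equation}
Moreover:
\begin{equation}\label{eq:heat2}
\#\{j:\lambda_j(V)<-\kappa\}\leq2\iint_{\{A>1/(8p')\}}e^{-\kappa t}p_t(x,x)\dd\mu(x)\frac{\mathrm dt}{t}.
\end{equation}
\end{theorem}

Inequality \eqref{eq:heat1} contains Theorem 1.1 of \cite{La}. In $\R^n$, the measure $p_t(x,x)\dd x\dd t/t$ gives the same mass to all the boxes $Q\times(r^2,4r^2)$, with $Q$ a cube of side $r$. Thus \eqref{eq:heat2} is a count of the cubes on which the Fefferman--Phong condition fails.

\subsection{Lieb--Thirring inequalities}

The quantity $\cP_\gamma$ only involves lowest eigenvalues. Theorem \ref{th:main} therefore turns bounds on one eigenvalue into bounds on all of them.

\begin{theorem}\label{th:LT}
For $\gamma\geq0$ and $q>0$ there is $C=C(\gamma,q)$ such that the following holds on every weighted manifold.
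\begin{enumerate}
\item Let $V$ be a potential and $\omega$ a Borel measure. If $|\lambda_1(sV,U)|^\gamma\leq s^q\omega(U)$ whenever $s\geq1$ and $U$ is unstable for $sV$, then $\cS_\gamma(V)\leq C\omega(M)$.
\item Let $F:M\times[0,\infty)\to[0,\infty]$ be a Borel function with $F(x,0)=0$ and $F(x,sv)\leq s^qF(x,v)$ for $s\geq1$. Assume that
\begin{equation}\label{eq:onebody}
|\lambda_1(W)|^\gamma\leq\int_MF(x,W(x))\dd\mu
\end{equation}
for all potentials $W\geq0$ with $\lambda_1(W)<0$. Then every potential $V$ satisfies
\[
\sum_{j:\,\lambda_j(V)<0}|\lambda_j(V)|^\gamma\leq C\int_MF(x,V_+(x))\dd\mu.
\]
\end{enumerate}
\end{theorem}

When $F$ is a power of $v$, \eqref{eq:onebody} is a Sobolev or Gagliardo--Nirenberg inequality. The case $\gamma=0$ is then the theorem of Li and Yau \cite{LY} and of Levin and Solomyak \cite{LS}. For $\gamma>0$, Frank, Lieb and Seiringer \cite{FLS} deduced a weak type bound at the exponent $\gamma$, and Lieb--Thirring inequalities at larger exponents. Here the exponent is kept, and $F$ need not be a power.

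\subsection{Examples}

\subsubsection{Critical cases}

In $\R^n$, Theorem \ref{th:LT} gives the Lieb--Thirring inequalities in their full range. This includes both the Cwikel--Lieb--Rozenblum inequality and Weidl's endpoint $n=1$, $\gamma=1/2$ \cite{We}, which now follows from $|\lambda_1(W)|^{1/2}\leq\frac12\int W$.

For a two-dimensional example, assume that $\mu(M)<\infty$ and that Trudinger's inequality $\int_Ue^{b\psi^2}\dd\mu\leq B\mu(U)$ holds for all open $U$ and all $\psi\in\Cc(U)$ with $\|\nabla\psi\|_2=1$. Let $V\geq0$ and $\tau>0$. If $U$ is unstable for $sV$, the inequality $vy\leq v\log_+(v/\tau)+\tau e^y$ with $v=V$, $y=b\psi^2$ gives $b\leq s\int_U(V\log_+(V/\tau)+B\tau)\dd\mu$. Hence, with an absolute constant:
\[
\cS_0(V)\leq\frac Cb\,\inf_{\tau>0}\int_M\Big(V\log_+\frac V\tau+B\tau\Big)\dd\mu.
\]
For planar domains this is Solomyak's $L\log L$ estimate \cite{So}.

\subsubsection{Spectral partitions}

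Let $\lambda_k=\lambda_k(0)$, and let $\mathcal L_k$ be the infimum of $\max_i\lambda_1(0,U_i)$ over $k$ disjoint nonempty open sets. Clearly $\lambda_k\leq\mathcal L_k$. Conversely, for each $q>0$ there is an integer $C_q$ such that on every manifold:
\[
\lambda_{C_qk}\geq\inf_{j\geq k}\,(k/j)^{1/q}\mathcal L_j.
\]
Indeed, if $\alpha$ denotes the right hand side, then $\cP_0(s\alpha)\leq ks^q$ for $s\geq1$, and Theorem \ref{th:main} applies to the constant potential $\alpha$. So a power lower bound for the $\mathcal L_k$, or for the higher order Cheeger constants, passes to the eigenvalues without the logarithm of \cite{LGT,LRTV}.

\subsubsection{Gaussian space}\label{ss:gauss}

Let $\mu$ be the standard Gaussian measure on $\R^n$ and $V=2$. The coordinate functions are eigenfunctions of $\Delta-V$ with eigenvalue $-1$, so $\cS_\gamma(V)\geq n$. For $\psi\in\Cc(U)$ with $\|\psi\|_2=1$, Jensen's inequality and Gross's inequality \cite{Gross} give
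\[
\log\frac1{\mu(U)}\leq\int\psi^2\log\psi^2\dd\mu\leq2\int|\nabla\psi|^2\dd\mu.
\]
A set which is unstable for $sV$ thus has measure at least $e^{-4s}$, and $\cP_\gamma(sV)\leq(2s)^\gamma e^{4s}$. Letting $n\to\infty$ proves the two claims made after Theorem \ref{th:main}.

\section{Some techniques of localization}\label{sec:tech}

\begin{remark}
In Sections \ref{sec:tech} and \ref{sec:heat} we work on a connected, relatively compact open set $\Omega$ with smooth, possibly empty, boundary. The density of $\mu$ is only assumed to be continuous and positive on $\overline\Omega$. The potential $V$ is bounded, nonnegative and not almost everywhere zero. All spectral quantities are those of $\Omega$.
\end{remark}

Let $\cH=H^1_0(\Omega)$ and $\mathrm dm=V\dd\mu$. We write $\langle\cdot,\cdot\rangle_m$ and $\|\cdot\|_m$ for the product and the norm of $L^2(m)$. For $\kappa>0$, the form
\[
\cE_\kappa(h)=\int_\Omega\big(|\nabla h|^2+\kappa h^2\big)\dd\mu
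\]
defines an equivalent Hilbert norm on $\cH$. For $s>0$, let $\sN_\kappa(s)$ be the number of $j$ with $\lambda_j(sV)<-\kappa$. Let $\sD_\kappa(s)$ be the largest number of disjoint open sets with $\lambda_1(sV,U_i)<-\kappa$. By the min-max principle, $\sD_\kappa\leq\sN_\kappa$.

\subsection{Separating functions}

\begin{lemma}\label{le:sep}
Let $f_1,\dots,f_\ell\in\cH$ be nonnegative, and let $f_i^\sharp=(f_i-\max_{j\neq i}f_j)_+$, an empty maximum being $0$. Then $0\leq f_i^\sharp\leq f_i$, and almost everywhere:
\begin{equation}\label{eq:sep}
\sum_i|\nabla f_i^\sharp|^2\leq2\sum_i|\nabla f_i|^2.
\end{equation}
If $\cE_{\kappa_i}(f_i^\sharp)<s\|f_i^\sharp\|_m^2$ for all $i$ in a set $J$, then there are disjoint open sets $(U_i)_{i\in J}$ with $\lambda_1(sV,U_i)<-\kappa_i$.
\end{lemma}

\begin{proof}
At each point at most one $f_i^\sharp$ is positive. Almost everywhere its gradient is $\nabla f_i-\nabla f_j$ for some $j\neq i$ (or $\nabla f_i$, if $\ell=1$), and the other gradients vanish. This gives \eqref{eq:sep}.

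Approximate each $f_i$ in $\cH$ by nonnegative Lipschitz functions $f_{i,r}$ with compact support. The open sets $U_i=\{f_{i,r}^\sharp>0\}$ are disjoint, and $(f_{i,r}^\sharp-1/r)_+$ has compact support in $U_i$. The lattice operations are continuous in $H^1$, so this function tends to $f_i^\sharp$. For $r$ large it satisfies the same strict inequality.
\end{proof}

\subsection{Critical coupling constants}\label{ss:coupling}

Fix $\kappa>0$. The natural map $\cH\to L^2(m)$ is compact and has dense range. Hence there are numbers $0<\sigma_1\leq\sigma_2\leq\cdots$ and functions $\phi_j\in\cH$, forming an orthonormal basis of $L^2(m)$, with $\cE_\kappa(\phi_j,h)=\sigma_j\langle\phi_j,h\rangle_m$ for all $h\in\cH$. We have
\begin{equation}\label{eq:BS}
\sN_\kappa(s)=\#\{j:\sigma_j<s\},
\end{equation}
since both sides are the largest dimension of a subspace on which $\cE_\kappa-s\|\cdot\|_m^2$ is negative definite. Bessel's inequality in $\cH$ reads $\sum\sigma_j\langle h,\phi_j\rangle_m^2\leq\cE_\kappa(h)$. Therefore
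\begin{equation}\label{eq:lowhigh}
\|h\|_m^2\leq\sum_{\sigma_j<s}\langle h,\phi_j\rangle_m^2+\frac{\cE_\kappa(h)}s.
\end{equation}
As $V$ is bounded, Weyl's estimate gives $\sigma_j\geq cj^{2/\dim M}$, and $\cS_\gamma(sV)$ grows at most polynomially in $s$. These two facts serve only to know that certain quantities are finite.

Let $L$ be the self-adjoint operator on $L^2(m)$ defined by $L\phi_j=\sigma_j\phi_j$.

\begin{lemma}\label{le:pos}
The contractions $e^{-tL}$ preserve positivity.
\end{lemma}

\begin{proof}
Let $f\geq0$ and $\tau>0$. Then $(1+\tau L)^{-1}f$ is the class in $L^2(m)$ of the solution $v\in\cH$ of $\tau\cE_\kappa(v,h)+\langle v,h\rangle_m=\langle f,h\rangle_m$, $h\in\cH$. The choice $h=v_-$ shows that $v_-=0$. Finally $e^{-tL}$ is the strong limit of $(1+tL/r)^{-r}$.
\end{proof}

\section{The heat trace and disjoint unstable sets}\label{sec:heat}

\subsection{An estimate on the heat trace}

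The next proposition is the heart of the proof. Rows of the heat kernel were used by Arora, Barak and Steurer \cite{ABS} to find one small set of low expansion in a graph. Random constructions of disjoint sets are the basis of \cite{LGT,LRTV}. Here we draw many rows at random, with the diagonal of the kernel as density.

\begin{proposition}\label{pr:trace}
Let $\kappa>0$ and $Z(t)=\sum_je^{-t\sigma_j}$. For every $t>0$:
\begin{equation}\label{eq:trace}
Z(t)\leq256\,\sD_\kappa\Big(-4\frac{Z'(t)}{Z(t)}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $Z=Z(t)$ and $\Theta=-Z'(t)/Z(t)$. The series
\[
k_x=\sum_je^{-t\sigma_j/2}\phi_j(x)\phi_j
\]
converges in $L^2(m;\cH)$. The function $k_x(y)$ is the kernel of $e^{-tL/2}$, so it is symmetric, and nonnegative $m\otimes m$-almost everywhere by Lemma \ref{le:pos}. With $\rho(x)=\|k_x\|_m^2$ we have
\[
\int\rho\dd m=Z,\qquad\int\cE_\kappa(k_x)\dd m(x)=\Theta Z.
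\]
Choose $x$ at random with law $Z^{-1}\rho\dd m$, and let $f=|k_x|/\sqrt{\rho(x)}\in\cH$. Then $\|f\|_m=1$ and $\E\,\cE_\kappa(f)=\Theta$. Moreover, $m$-almost everywhere:
\begin{equation}\label{eq:moments}
\E f^2=\frac\rho Z,\qquad\E f=\frac1Z\,e^{-tL/2}\sqrt\rho.
\end{equation}
The second identity is where positivity is used.

Let $\ell=\lceil Z/64\rceil$, let $f_1,\dots,f_\ell$ be independent copies of $f$, and set $b_i=\max_{j\neq i}f_j$. By \eqref{eq:moments},
\[
\E b_i\leq\Big(\sum_{j\neq i}\E f_j^2\Big)^{1/2}=\sqrt{(\ell-1)\rho/Z}.
\]
Since $f_i$ and $b_i$ are independent and $e^{-tL/2}$ is a contraction,
\[
\E\langle f_i,b_i\rangle_m\leq\frac{\sqrt{\ell-1}}{Z^{3/2}}\big\langle e^{-tL/2}\sqrt\rho,\sqrt\rho\big\rangle_m\leq\sqrt{\frac{\ell-1}Z}\leq\frac18.
\]
Now $(f_i^\sharp)^2\geq f_i^2-2f_ib_i$, so that $\E\|f_i^\sharp\|_m^2\geq3/4$. By Lemma \ref{le:sep}, $\E\sum_i\cE_\kappa(f_i^\sharp)\leq2\ell\Theta$. Hence some outcome satisfies
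\[
\sum_{i=1}^\ell\Big(\|f_i^\sharp\|_m^2-\frac{\cE_\kappa(f_i^\sharp)}{4\Theta}\Big)\geq\frac\ell4.
\]
Each term is at most $1$, so at least $\ell/4$ terms are positive. Lemma \ref{le:sep} then gives $\sD_\kappa(4\Theta)\geq\ell/4\geq Z/256$.
\end{proof}

\subsection{Estimation of the number of eigenvalues}

We read \eqref{eq:trace} as a differential inequality for $Z$. This follows Li and Yau \cite{LY}, who obtain one from a Sobolev inequality.

\begin{proposition}\label{pr:count}
For $0<\beta<1$ there is $C_\beta$, depending only on $\beta$, such that for all $\kappa,r>0$:
\begin{equation}\label{eq:count}
\sN_\kappa(r)\leq C_\beta\sup_{s\geq1}e^{-s^\beta}\sD_\kappa(sr)\leq eC_\beta\sum_{j\geq1}e^{-j^\beta}\sD_\kappa(jr).
\end{equation}
\end{proposition}

\begin{proof}
The second inequality follows by taking $j=\lceil s\rceil$. For the first, we replace $V$ by $rV$ and assume that $r=1$. The supremum, which we call $K$, is then finite and positive. By monotonicity, $\sD_\kappa(s)\leq eKe^{s^\beta}$ for all $s>0$.

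The function $y(t)=\log\big(Z(t)/(256eK)\big)$ is decreasing, and \eqref{eq:trace} gives $y\leq(-4y')^\beta$. If $y(1)>0$, then on $(0,1]$ we have $y>0$ and
\[
\big(y^{1-1/\beta}\big)'\geq\frac{1-\beta}{4\beta}.
\]
Integrating over $(0,1)$, we get in all cases $y(1)\leq\big(4\beta/(1-\beta)\big)^{\beta/(1-\beta)}$. By \eqref{eq:BS}, $\sN_\kappa(1)\leq eZ(1)\leq C_\beta K$.
\end{proof}

\subsection{Separation of the energy levels}

Let $\gamma>0$, and define
\[
\sN_*(s)=\sum_{k\in\Z}2^{k\gamma}\sN_{2^k}(s),\qquad\sD_*(s)=\sum_{k\in\Z}2^{k\gamma}\sD_{2^k}(s).
\]
Then $\sD_*\leq\sN_*$. Summing a geometric series for each eigenvalue gives
\begin{equation}\label{eq:dyadic}
2^{-\gamma}\cS_\gamma(sV)\leq\sN_*(s)\leq(1-2^{-\gamma})^{-1}\cS_\gamma(sV).
\end{equation}
Proposition \ref{pr:count} bounds $\sN_*$ in terms of $\sD_*$. But the sets counted by $\sD_*$ are disjoint only for a fixed $k$, and we need them to be disjoint for all $k$ at once. The idea is that an overlap between distant levels creates many eigenvalues at the deeper level.

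\begin{proposition}\label{pr:levels}
Let $s>0$ with $\sD_*(s)>0$, and let $\Lambda\geq1$ be an integer such that
\begin{equation}\label{eq:Lambda}
2^{\Lambda\gamma}\geq256\,\Lambda\,\frac{\sN_*(128s)}{\sD_*(s)}.
\end{equation}
Then $\cP_\gamma(8sV)\geq\sD_*(s)/(8\Lambda)$.
\end{proposition}

\begin{proof}
There is a finite set $I\subset\Z$, contained in one residue class modulo $\Lambda$, such that
\[
S:=\sum_{k\in I}2^{k\gamma}\sD_{2^k}(s)\geq\frac{\sD_*(s)}{2\Lambda}.
\]
Below, $k$ and $l$ range over $I$. For each $k$, choose $\sD_{2^k}(s)$ nonnegative Lipschitz functions $g_{k,i}$ with disjoint compact supports such that
\[
\|g_{k,i}\|_m^2=2^{k\gamma},\qquad\cE_{2^k}(g_{k,i})<s2^{k\gamma}.
\]
Let $G_k=\sum_ig_{k,i}$ and $R=\sum_kG_k^2$. Then $\int R\dd m=S$ and $\sum_{k,i}\cE_{2^k}(g_{k,i})\leq sS$. We measure the overlap of the levels by
\[
O=\sum_{l<k}\int_{\{R>0\}}\frac{G_k^2G_l^2}R\dd m.
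\]

\emph{Step 1: $O\leq S/32$.} On $\{R>0\}$ let $\chi_k=G_k/\sqrt R$. Since $\sum\chi_k^2=1$, every Lipschitz function $g$ satisfies there
\[
\sum_k|\nabla(\chi_kg)|^2=|\nabla g|^2+g^2\sum_k|\nabla\chi_k|^2.
\]
For $g=\sqrt R$ this gives $R\sum_k|\nabla\chi_k|^2\leq\sum_{k,i}|\nabla g_{k,i}|^2$. Let $h_{k,l,i}=\chi_kg_{l,i}$, extended by $0$ where $R=0$. Summing the same identity over $g=g_{l,i}$, we find
\[
\sum_{k,l,i}|\nabla h_{k,l,i}|^2\leq2\sum_{k,i}|\nabla g_{k,i}|^2.
\]
In particular the continuous functions $h_{k,l,i}$ belong to $\cH$. We also have $\sum_{l,i}h_{k,l,i}^2=G_k^2$. Therefore
\begin{equation}\label{eq:h}
\sum_{l<k}\sum_i\cE_{2^k}(h_{k,l,i})\leq2sS,\qquad\sum_{l<k}\sum_i\|h_{k,l,i}\|_m^2=O.
\end{equation}
For fixed $k$ and $l$, the $h_{k,l,i}$ have disjoint supports and satisfy $\|h_{k,l,i}\|_m^2\leq2^{l\gamma}$. Note that \eqref{eq:Lambda} implies $2^{\Lambda\gamma}\geq2$. So for fixed $k$ and $\|\phi\|_m=1$, Bessel's inequality gives
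\[
\sum_{l:\,l<k}\sum_i\langle h_{k,l,i},\phi\rangle_m^2\leq\sum_{l:\,l<k}2^{l\gamma}\leq2^{1-\Lambda\gamma}\,2^{k\gamma}.
\]
Apply \eqref{eq:lowhigh} to each $h_{k,l,i}$ with $l<k$, taking $\kappa=2^k$ and $128s$ in place of $s$. Summing and using \eqref{eq:BS}, \eqref{eq:h} and \eqref{eq:Lambda}, we obtain
\[
O\leq2^{1-\Lambda\gamma}\sN_*(128s)+\frac S{64}\leq\frac{\sD_*(s)}{128\Lambda}+\frac S{64}\leq\frac S{32}.
\]

\emph{Step 2: separation.} At each point let $G'$ and $G''$ be the largest and the second largest of the $G_k$, with $G''=0$ if $I$ has one element. Where $R>0$,
\[
(G'')^2\leq R-(G')^2\leq R-\frac1R\sum_kG_k^4=\frac2R\sum_{l<k}G_k^2G_l^2.
\]
By Step 1, $\|G''\|_m^2\leq S/16$ and $\|G'\|_m^2\geq15S/16$. We apply Lemma \ref{le:sep} to the whole family $(g_{k,i})$. At each point and for each $k$, at most one $g_{k,i}$ is nonzero. Hence
\[
\sum_{k,i}\|g_{k,i}^\sharp\|_m^2=\|G'-G''\|_m^2\geq\frac{(\sqrt{15}-1)^2}{16}\,S\geq\frac S2,
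\]
while $\sum_{k,i}\cE_{2^k}(g_{k,i}^\sharp)\leq2sS$. It follows that
\[
\sum_{k,i}\Big(\|g_{k,i}^\sharp\|_m^2-\frac{\cE_{2^k}(g_{k,i}^\sharp)}{8s}\Big)\geq\frac S4.
\]
The term of index $(k,i)$ is at most $2^{k\gamma}$, so the sum of $2^{k\gamma}$ over the positive terms is at least $S/4$. By Lemma \ref{le:sep}, these terms provide disjoint open sets with $\lambda_1(8sV,U_{k,i})<-2^k$. Thus $\cP_\gamma(8sV)\geq S/4$.
\end{proof}

\section{Proof of the main results}

Let $U_1,\dots,U_\ell$ be disjoint unstable sets, numbered so that $\lambda_1(V,U_i)$ is nondecreasing. The min-max principle gives $\lambda_j(V)\leq\lambda_1(V,U_j)$. This is the first inequality in \eqref{eq:main}.

For the second, exhaust $M$ by domains $\Omega_r$ as in Section \ref{sec:tech}, and use on $\Omega_r$ the bounded potential $\min(V,r)$. The corresponding min-max values decrease to $\lambda_j(V)$. The corresponding quantities $\cP_\gamma$, for the coupling constant $s$, are at most $\cP_\gamma(sV)$. So it is enough to treat a bounded potential on such a domain $\Omega$. We first do so when $V\geq0$, and then remove this assumption.

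\subsection{Proof of Theorem \ref{th:main} for nonnegative potentials}\label{ss:nonneg}

We may assume that $V$ is not almost everywhere zero. For $\gamma=0$, let $\kappa\to0$ in Proposition \ref{pr:count}, using $\sD_\kappa(s)\leq\cP_0(sV)$.

Let $\gamma>0$. Fix $a,b$ with $\beta<a<b<1$, and let $\nu=ab/(b-a)$. The constants below depend only on $\gamma,\beta,a,b$. The number
\[
K=\sup_{s\geq1}e^{-s^a}\sD_*(s)
\]
is positive, and it is finite by \eqref{eq:dyadic}. We sum \eqref{eq:count}, with exponent $b$, over $\kappa=2^k$. Young's inequality gives $(jr)^a\leq j^b/2+Cr^\nu$. Hence for $r\geq1$:
\begin{equation}\label{eq:apriori}
\sN_*(r)\leq CK\sum_{j\geq1}e^{(jr)^a-j^b}\leq Ke^{Cr^\nu}.
\end{equation}
Choose $s\geq1$ with $\sD_*(s)\geq\frac12Ke^{s^a}$. By \eqref{eq:apriori}, $\sN_*(128s)/\sD_*(s)\leq e^{Cs^\nu}$, so that \eqref{eq:Lambda} holds for some integer $\Lambda\leq Cs^\nu$. Proposition \ref{pr:levels} and $a>\beta$ now give
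\[
\cP_\gamma(8sV)\geq cKs^{-\nu}e^{s^a}\geq c'Ke^{(8s)^\beta}.
\]
On the other hand $\cS_\gamma(V)\leq2^\gamma\sN_*(1)\leq CK$, by \eqref{eq:dyadic} and \eqref{eq:apriori}. This proves \eqref{eq:main} for $V\geq0$.

\subsection{Removing the assumption on the sign}

The two signs of $V$ may almost cancel, so we cannot replace $V$ by $V_+$. Instead we change the measure by means of an obstacle problem. A different reduction to nonnegative potentials was used by Grigor'yan, Nadirashvili and Sire \cite{GNS}, to bound $\cS_0(V)$ from below in terms of $\int V$.

\begin{lemma}\label{le:obstacle}
Let $V\in L^\infty(\Omega)$ with $\lambda_1(V)<0$. There are $u\in\mathcal C^1(\overline\Omega)\cap H^2(\Omega)$ and $W\in L^\infty(\Omega)$ such that $0<u\leq1$ on $\overline\Omega$, and
\[
\Delta u=(V-W)u,\qquad W\geq0,\qquad W=0\ \text{ a.e. on }\{u<1\}.
\]
\end{lemma}

\begin{proof}
For $0<\varepsilon\leq1/2$ let $\theta_\varepsilon(\tau)=\min(1,(1-\tau)/\varepsilon)$. Consider the equation
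\[
\Delta u=\big(\theta_\varepsilon(u)V_+-V_-\big)u,
\]
with Neumann boundary conditions. The constant $1$ is a supersolution. The first Neumann eigenvalue of $\Delta-V$ is negative, and its eigenfunction $\phi$ is positive on $\overline\Omega$. Normalized by $\max\phi=1/2$, it is a subsolution. Monotone iteration gives a solution with $\phi\leq u_\varepsilon\leq1$.

We have $\Delta u_\varepsilon=(V-W_\varepsilon)u_\varepsilon$, where $W_\varepsilon=(1-\theta_\varepsilon(u_\varepsilon))V_+$ lies between $0$ and $V_+$ and vanishes on $\{u_\varepsilon\leq1-\varepsilon\}$. By elliptic regularity, the $u_\varepsilon$ are bounded in $W^{2,r}(\Omega)$ for every finite $r$. Along a sequence $\varepsilon\to0$ they converge in $\mathcal C^1(\overline\Omega)$ and weakly in $H^2$, and the $W_\varepsilon$ converge weakly-$*$ in $L^\infty$. The limits have the required properties.
\end{proof}

A tilde will denote the quantities relative to the measure $u^2\dd\mu$.

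\begin{proposition}\label{pr:sign}
We have $\cS_\gamma(V)=\tilde\cS_\gamma(W)$, and $\tilde\cP_\gamma(sW)\leq\cP_\gamma(8sV)$ for all $s\geq1$.
\end{proposition}

\begin{proof}
Multiplication by $u$ is an isomorphism of $\cH$, and an integration by parts gives
\[
Q_V(uh)=\int\big(|\nabla h|^2-Wh^2\big)u^2\dd\mu.
\]
So the min-max values coincide, which is the first claim.

Suppose that $\tilde\lambda_1(sW,U)<-\kappa$ with $\kappa\geq0$. Since $u=1$ where $W\neq0$, there is $h\in\Cc(U)$ such that
\[
\int\big(|\nabla h|^2+\kappa h^2\big)u^2\dd\mu<sw,\qquad w=\int Wh^2\dd\mu.
\]
Let $a=2s$ and $\psi=u^ah$, and set
\[
X=\int u^{2a-2}|\nabla u|^2h^2\dd\mu,\qquad Y=\int u^{2a}|\nabla h|^2\dd\mu.
\]
As $u\leq1$, we have $Y+\kappa\|\psi\|_2^2<sw$. From $V=W+\Delta u/u$ and $2\sqrt{XY}\leq aX+Y/a$ we get
\begin{align*}
\int V\psi^2\dd\mu&=w+\int\big\langle\nabla u,\nabla(u^{2a-1}h^2)\big\rangle\dd\mu\\
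&\geq w+(2a-1)X-2\sqrt{XY}\\
&\geq w+(a-1)X-\frac Ya\ \geq\ \frac w2+sX.
\end{align*}
Therefore
\[
\int\big(|\nabla\psi|^2+\kappa\psi^2\big)\dd\mu\leq2a^2X+2Y+\kappa\|\psi\|_2^2<8s^2X+2sw\leq8s\int V\psi^2\dd\mu.
\]
The function $\psi$ is $\mathcal C^1$ with compact support in $U$, so $\lambda_1(8sV,U)<-\kappa$. The second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $\lambda_1(V)\geq0$ there is nothing to prove. Otherwise, we apply the result of \ref{ss:nonneg} to $W$ and $u^2\dd\mu$, with the exponent $\beta'=(1+\beta)/2$. With Proposition \ref{pr:sign} this gives
\[
\cS_\gamma(V)\leq C\sup_{s\geq1}e^{-s^{\beta'}}\cP_\gamma(8sV).
\]
It remains to observe that $e^{-s^{\beta'}}\leq Ce^{-(8s)^\beta}$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:growth} and Theorem \ref{th:cap}}

Since $e^{-\sqrt s}\leq C_qs^{-q}$, Theorem \ref{th:main} implies
\begin{equation}\label{eq:poly}
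\cS_\gamma(V)\leq C(\gamma,q)\sup_{s\geq1}s^{-q}\cP_\gamma(sV).
\end{equation}
Applied to $\alpha V$, this gives Corollary \ref{cor:growth} for suprema and upper limits. For integrals, we integrate the bound $\cS_\gamma(\alpha V)\leq C\sum_je^{-\sqrt j}\cP_\gamma(j\alpha V)$ and use $\sum_jj^qe^{-\sqrt j}<\infty$.

\begin{proof}[Proof of Theorem \ref{th:cap}]
If $\int_FV\dd\mu>\capa(F,U)$, then $U$ is unstable. Conversely, Maz'ya's criterion \cite{Ma,Gr99} states that $Q_V\geq0$ on $\Cc(U)$ as soon as $\int_FV\dd\mu\leq\frac14\capa(F,U)$ for all compact $F\subset U$. Thus $\mathcal K(V)\leq\cP_0(V)\leq\mathcal K(4V)$, and the first part follows from Theorem \ref{th:main}.

As $\capa(F,U)\geq\capa(F)$, we also get $\cP_0(\alpha V)\leq(4\alpha)^q\mathcal M_q(V)$. With Corollary \ref{cor:growth}, this is the upper bound in the second part.

For the lower bound, assume that $\cS_0(\alpha V)\leq B\alpha^q$ for all $\alpha>0$. Let $c$ and $F_1,\dots,F_\ell$ be as in the definition of $\mathcal M_q$, and choose $\psi_i\in\Cc(M)$ with $\psi_i\geq1$ on $F_i$ and $c\|\nabla\psi_i\|_2^2<\int_{F_i}V\dd\mu$. We apply \ref{ss:coupling} to a large domain $\Omega$, a high truncation of $V$ and a small $\kappa>0$, so that $c\,\cE_\kappa(\psi_i)<m(F_i)$. By \eqref{eq:BS}, $\sigma_j\geq(j/B)^{1/q}$. The functions $e_i=m(F_i)^{-1/2}\mathbf 1_{F_i}$ are orthonormal in $L^2(m)$, and
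\[
m(F_i)\leq\langle e_i,\psi_i\rangle_m^2\leq\langle L^{-1}e_i,e_i\rangle_m\,\cE_\kappa(\psi_i).
\]
Hence
\[
\ell c\leq\sum_{i=1}^\ell\langle L^{-1}e_i,e_i\rangle_m\leq\sum_{j=1}^\ell\frac1{\sigma_j}\leq q'B^{1/q}\ell^{1-1/q},
\]
that is, $\ell c^q\leq(q')^qB$.
\end{proof}

\subsection{Proof of Theorem \ref{th:heat}}

This proof is independent of the previous ones. The comparison of $V$ with $1/t$ goes back to Cwikel \cite{Cw}, and the use of Bessel's inequality is in the spirit of Rumin \cite{Ru}.

By monotonicity we may assume that $V$ is bounded and $\kappa>0$. Let $H_0=\Delta+\kappa$ and $T_t=e^{-tH_0}$, with kernel $q_t=e^{-\kappa t}p_t$. This semigroup is symmetric and positive, and $T_t1\leq1$. For $\psi\in\Cc(M)$, set $\Psi(x,t)=T_t(V\psi)(x)$.

Let $a>0$ and $\Phi(\tau)=1+(\tau/a)^p$. By the Cauchy--Schwarz inequality,
\[
\Psi^2\leq T_t\big(\Phi(tV)\big)\;T_t\Big(\frac{V^2\psi^2}{\Phi(tV)}\Big).
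\]
The first factor is at most $2$ on $\{A\leq a\}$. Since $\int_0^\infty(1+\tau^p)^{-1}\dd\tau\leq p'$, we obtain
\begin{equation}\label{eq:good}
\iint_{\{A\leq a\}}\Psi^2\dd\mu\dd t\leq2\int_MV^2\psi^2\int_0^\infty\frac{\mathrm dt}{\Phi(tV)}\dd\mu\leq2ap'\int_MV\psi^2\dd\mu.
\end{equation}
By the spectral theorem, $2\iint\Psi^2\dd\mu\dd t=\|H_0^{-1/2}(V\psi)\|_2^2$. Therefore
\begin{equation}\label{eq:total}
\Big(\int_MV\psi^2\dd\mu\Big)^2\leq2\langle H_0\psi,\psi\rangle\iint\Psi^2\dd\mu\dd t.
\end{equation}
The choice $a=\sup A$ gives \eqref{eq:heat1}.

Now take $a=1/(8p')$. Let $E\subset\Cc(M)$ be a subspace of dimension $\ell$ on which $Q_V+\kappa\|\cdot\|_2^2$ is negative definite. For $\psi\in E\setminus\{0\}$, \eqref{eq:total} gives $\iint\Psi^2>\frac12\int V\psi^2$. By \eqref{eq:good}, at least half of $\iint\Psi^2$ is then carried by $\{A>a\}$.

Choose a basis $(\psi_j)$ of $E$ such that the $\Psi_j$ are orthonormal in $L^2(\mathrm d\mu\dd t)$. The functions $2^{-1/2}H_0^{-1/2}(V\psi_j)$ are orthonormal in $L^2(\mu)$, so Bessel's inequality gives
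\[
\sum_j\Psi_j(x,t)^2\leq2\big\|H_0^{1/2}q_t(x,\cdot)\big\|_2^2\leq\frac2{et}\big\|q_{t/2}(x,\cdot)\big\|_2^2=\frac2{et}\,q_t(x,x).
\]
The integral of the left hand side over $\{A>a\}$ is at least $\ell/2$. This proves \eqref{eq:heat2}.\qed

\subsection{Comparison with means over balls}

Recall that the relative Faber--Krahn inequality asks that, for some $b,\eta>0$ and all open sets $U\subset B(x,r)$:
\[
\lambda_1(0,U)\geq\frac b{r^2}\Big(\frac{\mu(B(x,r))}{\mu(U)}\Big)^{2/\eta}.
\]
On a complete manifold it implies that $\mu$ is doubling and that $p_t(x,y)\leq C\mu(B(x,\sqrt t))^{-1}e^{-d(x,y)^2/5t}$, see \cite{Gr94}. Summing over dyadic annuli gives $A\leq CN_p(V)$ for $\kappa=0$. So \eqref{eq:heat1} does contain Theorem 1.1 of \cite{La}.

Let $N_{p,R}$ be the Morrey norm restricted to balls of radius less than $R$. The following is a converse to Theorem 1.2 of \cite{La}.

\begin{proposition}\label{pr:converse}
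Let $M$ be complete and noncompact, with $\mu$ doubling. Assume that for some $p>1$ and some $C_0$,
\[
\int_MV\psi^2\dd\mu\leq C_0N_{p,R}(V)\int_M\big(|\nabla\psi|^2+R^{-2}\psi^2\big)\dd\mu
\]
for all $R>0$, $V\geq0$ and $\psi\in\Cc(M)$. Then $M$ satisfies a relative Faber--Krahn inequality.
\end{proposition}

\begin{proof}
Let $\eta\geq2p$ be a doubling exponent of $\mu$. Given $U\subset B(x,r)$ and $K\geq1$, set $R=Kr$ and $\delta=\mu(U)/\mu(B(x,R))$. By doubling, the density of $U$ in a ball of radius $\varrho<R$ is at most
\[
\min\big(1,C\delta(R/\varrho)^\eta\big)\leq C\big(\delta^{1/\eta}R/\varrho\big)^{2p}.
\]
Thus $N_{p,R}(\mathbf 1_U)\leq C\delta^{2/\eta}R^2$, and the hypothesis gives $1\leq C\delta^{2/\eta}(R^2\lambda_1(0,U)+1)$, with $C$ independent of $K$. A doubling measure on a complete noncompact manifold is reverse doubling. We can therefore fix $K$, independently of $x$, $r$ and $U$, so that $C\delta^{2/\eta}\leq1/2$. Then $\lambda_1(0,U)\geq cR^{-2}\delta^{-2/\eta}$, which implies the claim.
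\end{proof}

\section{Lieb--Thirring inequalities}

\begin{proof}[Proof of Theorem \ref{th:LT}]
Under the hypothesis of the first part, let $s\geq1$ and let the $U_i$ be disjoint and unstable for $sV$. Then
\[
\sum_i|\lambda_1(sV,U_i)|^\gamma\leq s^q\sum_i\omega(U_i)\leq s^q\omega(M).
\]
So $\cP_\gamma(sV)\leq s^q\omega(M)$, and \eqref{eq:poly} gives $\cS_\gamma(V)\leq C\omega(M)$.

For the second part, let $U$ be unstable for $sV$, and take $W=sV_+\mathbf 1_U$. Then $\lambda_1(W)\leq\lambda_1(sV,U)<0$, and \eqref{eq:onebody} gives
\[
|\lambda_1(sV,U)|^\gamma\leq\int_UF(x,sV_+(x))\dd\mu\leq s^q\int_UF(x,V_+(x))\dd\mu.
\]
We conclude by the first part, with $\mathrm d\omega=F(x,V_+(x))\dd\mu$.
\end{proof}

\end{document}
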